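\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cZ}{\mathcal Z}\newcommand{\cN}{\mathcal N}
\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}\newcommand{\bv}{\mathbf v}\newcommand{\bff}{\mathbf f}
\newcommand{\sE}{\mathsf E}\newcommand{\sn}{\mathsf n}\newcommand{\sj}{\mathsf j}\newcommand{\ct}{\mathsf c}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SW}{SW}\DeclareMathOperator{\Eu}{Eu}\DeclareMathOperator{\vd}{vd}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator*{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
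\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{S-duality for traces of Ext operators on projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective surface with $b_1=0$ and $p_g>0$. We compute, in every rank, the trace of an arbitrary product of Ext operators over the moduli spaces of stable sheaves on $X$. This is the instanton partition function of a necklace quiver gauge theory. The answer is a finite sum, weighted by Seiberg--Witten invariants, of theta products evaluated at the nodes of a spectral curve. Up to an explicit abelian factor and roots of unity, it is modular, elliptic in the positions of the operators, and symmetric in the operators. These are the properties predicted by S-duality for a torus with any number of marked points. We assume that rank and degree are coprime.
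\end{abstract}

\tableofcontents

\section{Introduction}

Generating series of virtual invariants of sheaves on a projective surface are expected to be modular. Kuhn and Tanaka \cite{KT} developed their blowup formula as a tool for exhibiting such structure. Physics predicts much more than the modularity of a single series. A surface $X$ and a rank $r$ should determine a two-dimensional conformal field theory \cite{GGP,FG}. The Vafa--Witten series is its partition function on a torus, and its correlation functions are integrals over products of moduli spaces. In this paper we compute these integrals for a torus with $n$ marked points.

Throughout, $(X,H)$ is a smooth polarized complex surface with $b_1(X)=0$ and $p_g(X)>0$. We write $K=K_X$ and $\chi=\chi(\cO_X)$, so that $e(X)=12\chi-K^2$.

\paragraph{Traces of Ext operators.}
Fix $r\ge2$ and $n\ge1$. For $i\in\Z/n$ choose divisor classes $c_i,L_i$ with $\gcd(r,c_iH)=1$, and a mass $m_i\in\C^*$. Let $M_i$ be a moduli space of stable sheaves of rank $r$ and first Chern class $c_i$. Its virtual dimension is $\vd=2rc_2-(r-1)c_i^2-(r^2-1)\chi$. We twist the universal sheaf $\cE_i$ formally so that $c_1(\cE_i|_{M_i\times pt})=0$, and consider
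\begin{equation}\label{eq:int}
\int_{[M_1]^{\rm vir}\times\dots\times[M_n]^{\rm vir}}\ \prod_{j=1}^n\Eu\big(-\RHom(\cE_{j-1},\cE_j\otimes L_j)\otimes e^{m_j}\big).
\end{equation}
Here $\RHom$ is taken along $X$, and $\Eu(A\otimes e^m)=\sum_k m^{\operatorname{rk}A-k}c_k(A)$. The $j$-th factor is the kernel of an \emph{Ext operator}. The sum of \eqref{eq:int} over all second Chern classes, with weights $\prod q_i^{\vd(M_i)/2}$, is the trace of the product of these operators.

\paragraph{S-duality.}
According to Witten \cite{Wi} and Gaiotto \cite{Ga}, the $q_i^r$ are coordinates near a boundary point of the moduli space of $n$-pointed elliptic curves, and the gauge theory is covariant under the mapping class group. Thus the trace should be modular, it should be elliptic in the marked points, and the operators should commute after analytic continuation. None of this is visible in \eqref{eq:int}.

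In rank one these properties follow from the theorem of Carlsson and Okounkov \cite{CO}. In higher rank Negu\c t \cite{Neg} found commutation relations between Ext operators and $W$-algebras, but these do not compute the traces. For $n=1$ and $L_1=0$ the integrals are virtual Euler characteristics, for which G\"ottsche and Kool \cite{GK1} conjectured a formula following Vafa and Witten \cite{VW}. In that case the blowup formula was established in \cite{KT,KLT}, and it was used in \cite{AKL} to compute the vertical Vafa--Witten series of rank two. Physical derivations are available for $r=2$, $n=1$ \cite{MM}, and in rank two for certain four-manifolds with a torus action \cite{CDR}. For $r,n\ge2$ and $X$ of general type we know of no formula in the literature, even a conjectural one.

\paragraph{The spectral curve.}
Put $\eps=e^{2\pi\mathrm i/r}$, $q=q_1\cdots q_n=e^{2\pi\mathrm i\tau}$, and
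\[\gamma_j=c_j-c_{j-1}+rL_j,\qquad \delta_j=\gamma_j-rK/2.\]
Choose $\zeta_j=e^{2\pi\mathrm i\alpha_j}$ and $a_j$, for $j\in\Z$, with $\zeta_{j+1}=q_j\zeta_j$ and $a_j-a_{j-1}=m_j$. The function
\[x(\zeta)=a_i+\sum_{j\le i}\frac{m_j}{\zeta_j/\zeta-1}-\sum_{j>i}\frac{m_j}{\zeta/\zeta_j-1}\]
is independent of $i$. It defines elliptic functions on $\C^*/q^\Z$:
\[g_0(\zeta)=\zeta x'(\zeta),\qquad g_k(\zeta)=x(\zeta)-x(\eps^k\zeta)\quad(0<k<r).\]
A \emph{node} is a pair of points $p$ and $p^*=\eps^{-k}p$ with $x(p)=x(p^*)$ and $0<k<r$. For small $q_i$ there are $n(r-1)$ nodes $\nu=(i,k)$ modulo $q^\Z$, where $1\le i\le n$ and
\[p_\nu\sim\mathrm i\,e^{\pi\mathrm ik/r}\,\zeta_i\,(q_im_{i+1}/m_i)^{1/2}.\]
Let $\theta(y)=\prod_{l\ge0}(1-q^ly)(1-q^{l+1}/y)$, and define
\[\Theta_\nu(\zeta)=\frac{\theta(p_\nu/\zeta)}{\theta(p^*_\nu/\zeta)},\qquad
C_{\nu\mu}=\frac{\Theta_\nu(p_\mu^*)}{\Theta_\nu(p_\mu)},\qquad
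B_\nu=-\eps^k\prod_{\mu\ne\nu}\Theta_\nu(p_\mu)\prod_{j=1}^n\Theta_\nu(\zeta_j).\]
Note that $C_{\nu\mu}=C_{\mu\nu}$. For a tuple $\beta=(\beta_\nu)$ of Seiberg--Witten basic classes put $\SW(\beta)=\prod_\nu\SW(\beta_\nu)$ and
\[R_\beta=\prod_{\nu<\mu}C_{\nu\mu}^{\beta_\nu\beta_\mu}\prod_{\nu=(i,k)}\Big(B_\nu^{\beta_\nu^2}\,\eps^{k\,c_n\beta_\nu}\prod_{j=1}^n\Theta_\nu(\zeta_j)^{-\gamma_j\beta_\nu}\Big).\]
We need four more products. In them $1\le j\le n$, the index $l>j$ runs over $\Z$, and $p$ runs over $\C^*/q^\Z$:
\begin{align*}
\mathcal U&=\prod_{j,\,l>j}\big(1-(\zeta_l/\zeta_j)^r\big)^{\gamma_j(rK-\gamma_l)/r},\\
\mathcal A&=\prod_{j,\,l>j}\Big(\frac{(1-(\zeta_l/\zeta_j)^r)^{1/r}}{1-\zeta_l/\zeta_j}\Big)^{\delta_j\delta_l}\prod_{j,\nu}\Theta_\nu(\zeta_j)^{K\delta_j/2},\\
\mathcal T&=\prod_{\substack{0<k,k'<r\\k\ne k'}}\Big(\prod_{g_{k'}(p)=0}g_k(p)\prod_jg_{k'}(\eps^{-k}\zeta_j)\Big),\\
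\mathcal B&=\Big(\frac{\eta(r\tau)}{\eta(\tau)^r}\Big)^{12n}\,\mathcal T\,\prod_\nu\big(g_0(p_\nu)-g_0(p_\nu^*)\big)^6\prod_{\nu<\mu}C_{\nu\mu}^6.
\end{align*}

\paragraph{Main results.}
Write $[F]$ for $F$ divided by its leading term as a series in the $q_i^{1/2}$. Put $\kappa_r=\prod_{0<k\le l<r}(1-e^{\pi\mathrm i(k+l)/r})$.

\begin{theorem}[Trace formula]\label{th:main}
For all second Chern classes, the integral \eqref{eq:int} is the coefficient of $\prod_iq_i^{\vd(M_i)/2}$ in
\[\Psi=\big(r^{2-\chi}\kappa_r^{K^2}\big)^n\prod_{j=1}^nm_j^{-\chi+\gamma_j(rK-\gamma_j)/2}\cdot\mathcal U\cdot\Big[\frac{\mathcal A\,\mathcal B^{K^2/24}}{\eta(\tau)^{e(X)}}\Big]\sum_\beta\SW(\beta)R_\beta .\]
\end{theorem}

Since $\vd(M_i)$ is fixed modulo $2r$, the trace is a linear combination of the series obtained from $\Psi$ by multiplying the $q_i^{1/2}$ by $2r$-th roots of unity.

\begin{theorem}[S-duality]\label{th:S}
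Let $\widehat\Psi=q^{-\chi/2+r^2K^2/24}\,\Psi/\mathcal U$. Some power $\widehat\Psi^N$ continues to a single-valued meromorphic function of $(\tau,\alpha,m)\in\mathbb H\times\C^n\times\C^n$ with the following properties.
\begin{enumerate}
\item It is invariant under $\alpha_j\mapsto\alpha_j+1$ and $\alpha_j\mapsto\alpha_j+r\tau$.
\item Under a congruence subgroup depending only on $r$, it transforms as a Jacobi form of index zero and weight $N\mathsf w$, where
\[\mathsf w=-\frac{e(X)}2+\frac{r-1}{2r}\sum_{j=1}^n\gamma_j(rK-\gamma_j).\]
\item It is unchanged when the triples $(\alpha_j,m_j,\gamma_j)$ are permuted and $c_n$ is kept fixed.
\end{enumerate}
\end{theorem}

In other words, once the abelian factor $\mathcal U$ is removed, Ext operators have the correlation functions of fields of dimension $\frac{r-1}{2r}\gamma(rK-\gamma)$ which are mutually local up to roots of unity.

\begin{example}
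Let $r=2$, $n=1$ and $L_1=0$. Then $p=-q^{1/2}\zeta_1$ and $B=\Theta(\zeta_1)=\theta_3/\theta_4$, where $\theta_3,\theta_4=\sum_l(\pm1)^lq^{l^2/2}$. One finds
\[m_1^{\chi}\Psi=2^{2-\chi+K^2}\big[\eta(\tau)\big]^{-12\chi}\Big[\frac{\eta(2\tau)^2}{\theta_3}\Big]^{K^2}\sum_\beta\SW(\beta)(-1)^{c_1\beta}\Big(\frac{\theta_3}{\theta_4}\Big)^{\beta K}.\]
This is the formula of \cite{VW,GK1}.
\end{example}

\begin{remark}
On a blowup the sum over $\beta$ factorizes, so Theorem \ref{th:main} contains an explicit blowup formula for \eqref{eq:int}. Modular transformations outside the congruence subgroup are expected to mix $\Psi$ with contributions of monopole components. We do not study those components here.
\end{remark}

\paragraph{Strategy of the proof.}
There are three steps.
\begin{enumerate}
\item \emph{Integrate over Hilbert schemes.} We solve Nekrasov's Dyson--Schwinger equation \cite{Nek} to second order for an arbitrary insertion. The leading order is due to Marshakov and Nekrasov \cite{MN}. For Segre and Verlinde insertions, the coefficient of $K^2$ was conjectured in \cite{GM} and proved in \cite{LLS}.
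\item \emph{Raise the rank.} We evaluate Mochizuki's formula one residue at a time. The idea of moving his residue along a rational curve comes from the rank two work of G\"ottsche, Nakajima and Yoshioka \cite{GNY}. We use symmetric products of curves as in \cite{OP}. Joyce has announced a structure theorem of similar shape, with unspecified universal functions.
\item \emph{Glue.} Coupling the $n$ moduli spaces is an exactly Gaussian problem. Its critical point is a nodal member of the family of curves of Nekrasov and Pestun \cite{NP}, as predicted for $n=1$ by Donagi and Witten \cite{DW}. The normalization of this curve also governs the rank one trace, so the infinite determinant cancels against the formula of \cite{CO}. The main work is the coefficient of $K^2$. We compute it from the Steinberg relation and reciprocity laws.
\end{enumerate}

\paragraph{Structure of this paper.}
Section \ref{sec:bg} states the results that we quote. Sections \ref{sec:hilb}, \ref{sec:rank} and \ref{sec:glue} carry out the three steps. The theorems are proved in Section \ref{sec:proofs}.

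\subsection*{Conventions}
The symbol $\oint$ includes the factor $1/2\pi\mathrm i$. For a $K$-theory class $\cE$ on $B\times X$ and a function $g$, we write $g(\cE)$ for the sum of the values of $g$ at the Chern roots of $\cE$. We say that $\cE$ has \emph{trace} $a\in\C$ if, after a formal twist, $c_1(\cE|_{B\times pt})=a$. Products of $H^2(X)$-valued quantities use the intersection form.

\section{Background}\label{sec:bg}

\paragraph{Seiberg--Witten invariants.}
We use the convention $\SW(0)=1$; see \cite{DKO,CK} for the following facts. There are finitely many basic classes. They are algebraic and satisfy
\[\beta^2=\beta K,\qquad \SW(K-\beta)=(-1)^\chi\SW(\beta).\]
Write $K=K_0+\sum E$, where $K_0$ comes from the minimal model and the $E$ are orthogonal exceptional classes of square $-1$. Then
\begin{equation}\label{eq:SW}
\sum_\beta\SW(\beta)e^\beta=\Sigma_0\prod_E(1+e^E).
\end{equation}
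If the minimal model is a K3 surface, $\Sigma_0=1$. If it is of general type, $\Sigma_0=1+(-1)^\chi e^{K_0}$. Otherwise it is elliptic with fibre class $F$. Then $\Sigma_0$ is divisible by $(1-e^F)^{\chi-2}$ and involves only rational multiples of $F$.

\paragraph{Mochizuki's formula.}
Let $\bv$ be a Chern character of rank $r$, first Chern class $c$ and Euler characteristic $\chi_\bv$. We define a linear functional $I_\bv$ on polynomials $\Phi$ in the K\"unneth components of $\operatorname{ch}\cE$, where $\cE$ has trace zero. It extends to any trace by twisting. For $r=1$ it is integration over $X^{[c_2]}$, with $\cE=\mathcal I(c)$. For $r>1$ put
\begin{multline}\label{eq:rec}
I_\bv(\Phi)=\frac r{r-1}\sum_{\beta,d}\SW(\beta)\Res_{t=0}\,(-t)^{\chi_\bv-1}dt\int_{X^{[d]}}c_d(\cO(\beta)^{[d]})\\
\times I_{\bv-\operatorname{ch}\mathcal I(\beta)}\Big(\Phi(\cL\oplus\cF)\frac{\Eu\RHom(\cL,\cF)\,\Eu\RHom(\cF,\cL)}{\Eu\RHom(\cO\otimes e^t,\cF)}\Big).
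\end{multline}
Here $\cL=\mathcal I(\beta)\otimes e^t$, and $\cF$ has rank $r-1$ and trace $-t$.

\begin{theorem}[Mochizuki]\label{th:moc}
Suppose $\gcd(r,cH)=1$. After twisting $\bv$ by a sufficiently large multiple of $H$, we have $\int_{[M(\bv)]^{\rm vir}}\Phi=I_\bv(\Phi)$ for all $\Phi$.
\end{theorem}

This is \cite[Theorem 7.5.2]{Moc}. Unwinding \eqref{eq:rec} gives the iterated residue of \cite[Theorem 2.1]{GK2}, whose variables are the successive values of $-t$. The inequalities imposed there hold after a large twist, because there are finitely many basic classes.

\paragraph{Rank one traces.}
By \cite[Theorem 1]{CO}, Ext operators of rank one are vertex operators. Commuting them around the trace, as in the proof of \cite[Corollary 1]{CO}, shows that for $r=1$ the trace divided by its leading term is
\begin{equation}\label{eq:CO}
\big[\eta(\tau)\big]^{-e(X)}\prod_{j,\,l>j}(1-\zeta_l/\zeta_j)^{(K/2+\delta_j)(K/2-\delta_l)}.
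\end{equation}
By polynomiality this also holds for rational classes $L_j$.

\section{Integrals over Hilbert schemes}\label{sec:hilb}

\subsection{Potentials}
A \emph{potential} is a triple $(V,P,f)$ of holomorphic germs in a variable $x$, where $P$ takes values in $H^2(X,\C)$. Choose $\bff=\bff^0+\bff^2+f[pt]$ with $(\bff^0)''=-V$ and $(\bff^2)'=P$. For $\cE$ of rank $r$ and trace $a$, take the germs at $a/r$ and put
\[\Phi(\cE)=\exp\int_X\big((1-\tfrac12K\partial_x+\chi[pt]\partial_x^2)\bff\big)(\cE).\]
By Riemann--Roch, $V$ contributes $\exp(-V(R\Gamma\cE))$. Derivatives of $\Phi$ with respect to the potential give all polynomials in the K\"unneth components.

For small $\lambda$ write
\[x=u+z+z^*,\qquad z^*=\lambda/z,\qquad s=z-z^*.\]
An annulus in $z$ doubly covers a disc in $x$, with involution $*$. Integrals are taken over its outer boundary. Expand a function of $x$ as $g=\sum g_kz^k=g_++g_0+g_-$, so that $g_-(z)=g_+(z^*)$, and define
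\[\la g,h\ra=\sum_{k>0}kg_kh_{-k}=-\oint g\,dh_-,\qquad \sE(g)=\sum_{k>0}\lambda^kg_{2k}=\frac12\oint g\,d\log\Big(1-\frac\lambda{z^2}\Big).\]
The form $\la\,,\ra$ is symmetric. Determine $u$ by $ru-V_{-1}=a$, and put
\[y=z^re^{V_-}=x^r(1-a/x+\cdots),\qquad\omega=\log(y/y^*),\qquad q=-\lambda e^{-V_0/r}.\]
Until \S\ref{ss:curve}, the letter $q$ has this meaning. There is a factorization
\begin{equation}\label{eq:fact}
y-y^*=s\,e^{U(x)}\prod_{k=1}^{r-1}(x-x_k),\qquad x_k=u+z_k+z_k^*,
\end{equation}
with $z_k\sim\mathrm i\,e^{\pi\mathrm ik/r}\sqrt{-\lambda}$. We call the $z_k$ and $z_k^*$ the \emph{roots}. Put
\[W=U-\tfrac12(V-V_0),\qquad \sj=e^{U_0+2\sE(U)-\sE(V)}\prod_k(z_k^*-z_k).\]
Using $kV_k=V'_{k-1}-\lambda V'_{k+1}$, and evaluating $(y-y^*)/s$ at $z=\pm\sqrt\lambda$, we obtain
\begin{equation}\label{eq:J}
J:=\frac{\partial(a,r\log q)}{\partial(u,\log\lambda)}=(r-V'_{-1})^2-\lambda(V'_0)^2=\prod_{z=\pm\sqrt\lambda}\frac{z\partial_z\omega}2=(-\lambda)^{1-r}\sj^2.
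\end{equation}
Since $e^{-\omega}$ is small on the contour, $\oint\log(1-e^{-\omega})d\omega=0$. By \eqref{eq:fact} this says
\begin{equation}\label{eq:dilog}
rU_0+\sE(V)=\la W,V\ra-\frac12\sum_k\big(V_+(z_k)+V_+(z_k^*)\big).
\end{equation}

For $v\in\C^*$ we use the symbol $h_v=\log v^*+\log(1-v/z)+\log(1-v/z^*)$, with the rules
\begin{gather*}
(h_v)_0=\log v^*,\qquad\la h_v,g\ra=-g_+(v),\\
\la h_v,h_{v'}\ra=-\log(1-vv'/\lambda),\qquad\sE(h_v)=\tfrac12\log(1-v^2/\lambda).
\end{gather*}
If $v^*$ lies beyond the outer boundary, then $h_v$ is the function $\log(x(v)-x)$ and the rules are identities. For basic classes $\beta_1,\dots,\beta_{r-1}$ define
\[\bP=P+KU+\sum_k\big((K-\beta_k)h_{z_k}+\beta_kh_{z_k^*}\big),\]
\begin{multline}\label{eq:T}
T_\beta=\sj^{2-\chi}\exp\Big(\oint\big(f-\tfrac12KP\big)d\log y+\frac\chi2\la V,V\ra\\-\frac12\la\bP,\bP\ra+c\,\bP_0+K\sE(\bP)\Big).
\end{multline}
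We set $\la h_v,h_{v^*}\ra=0$. This is harmless, since its coefficient $\beta_k(K-\beta_k)$ vanishes. Note that $\oint g\,d\log y=rg_0-\la g,V\ra$.

\subsection{The rank one formula}

\begin{proposition}\label{pr:one}
For $r=1$ we have
\[\sum_{d\ge0}q^d\int_{X^{[d]}}\Phi(\mathcal I(c)\otimes e^a)=e^{-\chi(\cO(c))V_0}\,J^{-1}\,T.\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to $\C^2$.} Let $Z$ be the same series for $\C^2$ and scalar $\bff$, defined equivariantly. Let $t_1,t_2$ be the cotangent weights, $\varkappa=t_1+t_2$ and $\hbar=t_1t_2$. By the universality theorem of \cite{EGL}, in the form of \cite[\S3.1]{CO}, and multiplicativity under disjoint unions,
\[\hbar\log Z=F_0+\varkappa F_1+\hbar F_2+\varkappa^2F_3+\cdots\]
is a power series. Moreover, the logarithm of our series is obtained by substituting $\bff$, $a+c$, $K$, $c_2(X)$ for $\bff,a,\varkappa,\hbar$ and integrating over $X$.

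Localization makes $Z$ a sum over partitions; let $\mathbb E$ denote the normalized average. Put $Y(x)=\prod(x-x_l)$, the product over the Chern roots of $\mathcal I\otimes e^a$. Adding a box multiplies the weight of a partition by $qe^{V(x)}/Y_{\rm new}(x+\varkappa)Y_{\rm old}(x)$, evaluated at the content of the box. Hence residues cancel, and
\begin{equation}\label{eq:loop}
\mathbb E\big(Y(x+\varkappa)-qe^{V(x)}/Y(x)\big)\simeq0,
\end{equation}
where $\simeq$ means equality up to functions holomorphic at $a$ \cite{Nek}. Write
\[\sn(x)=\mathbb E\log Y(x+\varkappa/2)=\sn_0+\varkappa\sn_1+\hbar\sn_2+\varkappa^2\sn_3+\cdots.\]
It equals $\log(x-a+\varkappa/2)+O(x^{-2})$ at infinity. Denoting variations by a dot,
\begin{equation}\label{eq:var}
\hbar\,(\log Z)^{\boldsymbol\cdot}=\oint\Big(\dot\bff+\frac{\varkappa^2-2\hbar}{24}\dot V+\cdots\Big)d\sn .
\end{equation}

\emph{Step 2: the first two orders.} Given the behaviour at infinity, \eqref{eq:loop} determines $\sn_0$ and $\sn_1$ order by order in $q$, so it suffices to verify a solution. As $yy^*=-qe^V$, we have $\sn_0=\log y$. Differentiating this equation at fixed $x$ and $q$ gives $\dot\sn_0dx=-\dot a\,dz/z-d(\dot\bff')_-$. Hence the second variation of $F_0$ is
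\begin{equation}\label{eq:second}
-\la\dot\bff',\dot\bff'\ra+2\dot a(\dot\bff')_0-\dot a^2V_0.
\end{equation}
The terms in $\dot a$ follow from translation invariance. In particular the variance of $\log Y(x)$ is $-\hbar\lambda/s^4+\cdots$. Its higher cumulants are $O(\hbar^2)$.

Put $\ct=\coth(\omega/2)$. The coefficients of $\varkappa$, $\hbar$ and $\varkappa^2$ in \eqref{eq:loop} say that $y-y^*$ times each of the following is $\simeq0$:
\begin{equation}\label{eq:orders}
\sn_1+\frac{\ct\sn_0'}2,\qquad \sn_2-\frac{\lambda\ct}{2s^4},\qquad
\sn_3+\frac{\sn_0''}8+\frac{\sn_0'\sn_1}2+\ct\Big(\frac{\sn_1^2+\sn_1'}2+\frac{\sn_0'^2}8\Big).
\end{equation}
Since $2\sn_0'=V'+\omega'$, the first is solved by $\sn_1=-\ct\omega'/4+o$, where $o\,dx=dz/z+\frac12d(W_+-W_-)$. Indeed, $2\sinh(\omega/2)=se^W/\sqrt\lambda$ gives
\[\sn_1dx=\tfrac12dz/z-\tfrac12d\log(1-\lambda/z^2)-dW_-,\]
which has the right form at infinity. Therefore
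\[\dot F_1=-\tfrac12(\dot\bff')_0+\sE(\dot\bff')-\la\dot\bff',W\ra,\qquad\partial_aF_1=\tfrac12V_0+U_0.\]
The second formula is the case $\dot\bff'=-V$, combined with \eqref{eq:dilog}.

\emph{Step 3: the second order.} We claim that
\begin{equation}\label{eq:F23}
\begin{aligned}
12F_2&=-V_0-\tfrac12\log J+\tfrac12\la V,V\ra,\\
F_3-F_2&=\tfrac14\log J-U_0-\tfrac12\la W,W\ra-\tfrac18\la V,V\ra.
\end{aligned}
\end{equation}
By \eqref{eq:J} and \eqref{eq:dilog}, the last expression equals $\sE(U)-\frac12\la U,U\ra$. Together with Steps 1 and 2 this gives the proposition.

Take a variation with $\dot V_0=\dot V_1=0$. It fixes $a,q,u,\lambda$. The form $\dot\omega\,dx$ has a single-valued primitive $\xi$ with $\xi^*=-\xi$, and $\oint\dot\bff\,d\sn_k=-\oint\xi\sn_kdx$ for $k=2,3$. Since $\xi/(y-y^*)$ is holomorphic in $x$, we may compute these integrals as if the expressions \eqref{eq:orders} were zero.

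An integrand fixed by $*$ is a function of $x$, and contributes its residues at the two branch points. At such a point $b$ we have $\omega\sim k\sqrt{x-b}$, and
\[\ct\xi\sim\tfrac43(\dot k/k)(x-b),\qquad s^4\sim16\lambda(x-b)^2,\qquad\ct\omega'/4\sim\frac1{4(x-b)}.\]
The two values of $\dot k/k$ add up to $\dot J/J$. So the residues contribute $-\dot J/24J$ to $\dot F_2$. They contribute $\frac43(\frac1{32}+\frac18)\dot J/J$ to $\dot F_3$.

What remains is the $*$-invariant part of the terms following $\sn_3$ in \eqref{eq:orders}. As $2\ct'=(1-\ct^2)\omega'$, it equals $V''/16+(\ct o)'/2$. After an integration by parts it contributes
\[-\oint\big(\dot\omega V'/16+\dot Wo\big)dx=-\tfrac18\la\dot V,V\ra-\dot U_0-\la\dot W,W\ra.\]
Adding the second term of \eqref{eq:var}, we get
\[\dot F_2=-\frac{\dot J}{24J}+\frac{\la\dot V,V\ra}{12},\qquad\dot F_3=\frac{5\dot J}{24J}-\dot U_0-\la\dot W,W\ra-\frac{\la\dot V,V\ra}6.\]
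This agrees with the variation of \eqref{eq:F23}.

Both sides of \eqref{eq:F23} behave alike under affine changes of $x$ and under adding a constant to $V$. So their difference is a power series in $\lambda V_1^2$. To find it, take $e^V=1+bx$ and $a=0$. Then $\int_{X^{[d]}}c(\cO^{[d]})=0$ for $d>0$, so $F_2=F_3=0$. Here $y=z-v$ for some constant $v$, whence $U=0$, $V_0=0$ and $\log J=\la V,V\ra=-\log(1-v^2/\lambda)$. So the right sides of \eqref{eq:F23} vanish too.
\end{proof}

\section{Raising the rank}\label{sec:rank}

\begin{proposition}\label{pr:rank}
Suppose $r=1$ or $\chi_\bv>(r-2)\chi$. Put $N_\bv=-\frac12\big(\vd+(r-1)(2-\chi+cK)\big)$. Then
\[I_\bv(\Phi)=r\Res_{\lambda=0}\frac{d\lambda}\lambda\,\frac{(-\lambda)^{N_\bv}e^{-\chi_\bv V_0}}{r-V'_{-1}}\sum_\beta\SW(\beta)T_\beta.\]
\end{proposition}

We first show that the sum over $\beta$ has no poles when roots collide.

\begin{lemma}\label{le:poly}
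Let $V,P,f,U$ be polynomials with nilpotent coefficients, and regard the $z_k$ in \eqref{eq:T} as indeterminates. Then $\sum_\beta\SW(\beta)T_\beta$ is a symmetric polynomial in the $z_k+z_k^*$.
\end{lemma}

\begin{proof}
Put $b(z_k)=K-\beta_k$ and $b(z_k^*)=\beta_k$. The part of $T_\beta$ that involves the roots is
\[\prod_k(z_k^*-z_k)^{2-\chi}\prod_v(v^*)^{c\,b(v)}e^{b(v)(P+KU)_+(v)}\prod_{\{v,v'\}}(1-vv'/\lambda)^{b(v)b(v')}.\]
Here $v,v'$ run over the roots, with $v'=v$ allowed and $v'=v^*$ omitted. The sum is invariant under permutations and under $z_k\mapsto z_k^*$, because $\SW(K-\beta)=(-1)^\chi\SW(\beta)$. So it suffices to show that it is a Laurent polynomial.

The sum factorizes according to \eqref{eq:SW}. An exceptional class gives a factor
\[\sum_{v_k\in\{z_k,z_k^*\}}\ \prod_kF(v_k)\prod_{k\le l}(1-v_kv_l/\lambda)^{-1},\]
where $F$ is a Laurent polynomial. This is an alternating sum divided by the Weyl denominator of $Sp(2r-2)$, hence a Laurent polynomial.

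It remains to cancel $\prod(z_k^*-z_k)^{2-\chi}$. For general type, every term of the factor coming from $\Sigma_0$ is divisible by $\prod(z_k^*-z_k)^{K_0^2}$. Noether's inequality gives $K_0^2\ge\max(1,2\chi-6)\ge\chi-2$. For elliptic surfaces this factor is a product over $k$. Its $k$-th term is a multiple of $\Sigma_0$, evaluated at a character which is trivial when $z_k=z_k^*$. It is therefore divisible by $(z_k^*-z_k)^{\chi-2}$. For K3 surfaces $\chi=2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:rank}]
For $r=1$ use Proposition \ref{pr:one} and \eqref{eq:J}. We proceed by induction and may assume $a=0$. By homogeneity both sides depend on finitely many Taylor coefficients of the potential, and they are entire in these. So we may assume that $V,P,f$ are polynomials with coefficients in the maximal ideal of an Artin ring $\mathbb A$.

\emph{Step 1: the term $\beta=0$ of \eqref{eq:rec}.} Only $d=0$ contributes. Fix $t\ne0$ and write $t=u+w+w^*$ with $w^*$ small. Put $g=\log(t-x)=h_{w^*}$. By Serre duality the potential acting on $\cF$ is
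\[(V-g,\ P+Kg,\ f+K^2g/2).\]
We mark the quantities attached to it with a subscript $F$. The trace condition becomes $ru+w-V_{-1}=0$, and
\[y_w:=(x-t)y_F=z^r(1-w/z)e^{V_-}.\]
Modulo nilpotents, $(y_w-y_w^*)/s$ is monic of degree $r-1$ in $x$. So $y_w-y_w^*$ has a factorization \eqref{eq:fact} in which $U$ and $\prod(x-x_k)$ have coefficients in $\mathbb A[w,\lambda]$. Let $T^w_\beta$ be the expression \eqref{eq:T} formed with this $U$ and these roots, and with $y=z^re^{V_-}$.

For small $\lambda$, the points $x_1,\dots,x_{r-2}$ are near $u$, while $x_{r-1}$ is near $t$. Let $z_{r-1}$ be its small preimage. Then $U_F=U+h_{z_{r-1}}-g$, so $\bP_F=\bP$ when $\beta_{r-1}=0$. Put $\mathsf k=f-\frac12KP-\chi V$. We have $2\sE(g)=-\la g,g\ra=\log(1-w^*/w)$ and $\mathsf k(t)=\mathsf k_0+\mathsf k_+(w)+\mathsf k_+(w^*)$. Substitution gives
\[\Phi(\cO\otimes e^t)\,T_F=\frac{w^{\chi-2}e^{\mathsf k_+(w)-\chi V_0}}{1-w^*/w}\,T^w,\qquad
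\frac{dt}{r-1-V'_{F,-1}}=\frac{(1-w^*/w)\,dw}{r-V'_{-1}}.\]
The second identity compares two expressions for $du\,dt/da$. So this term of \eqref{eq:rec} is the part with $\beta_{r-1}=0$ of
\begin{equation}\label{eq:w}
r\Res_{\lambda=0}\frac{d\lambda}\lambda\oint\frac{dw}w\,\frac{(-\lambda)^{N_\bv-\chi_\bv+1}(-tw)^{\chi_\bv-1}e^{\mathsf k_+(w)-\chi_\bv V_0}}{r-V'_{-1}}\sum_\beta\SW(\beta)T^w_\beta .
\end{equation}

\emph{Step 2: the other terms.} We show that the term $\beta$ of \eqref{eq:rec} is the part of \eqref{eq:w} with $\beta_{r-1}=\beta$.

If $\beta$ is the class of a smooth connected curve $C$, then $c_d(\cO(\beta)^{[d]})$ is the class of the symmetric product $C^{(d)}$. On it, $\mathcal I(\beta)-\cO$ is the pushforward of a line bundle on $C$. The integral of any fixed polynomial in the K\"unneth components is polynomial in $\beta$. So we may compute as if $C$ existed, with genus $\beta^2+1$.

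Let $\psi$ and $\vartheta$ be the point class and the theta class of $C^{(d)}$, and put $\xi=t-\psi$. Riemann--Roch and Poincar\'e's formula give, for all functions $F,A,B$,
\begin{gather*}
F(\cL)-F(t)=\beta F'(\xi)+[pt]\big((\beta^2/2-d)F''(\xi)-\vartheta F'''(\xi)\big),\\
\int_{C^{(d)}}A(\psi)e^{\vartheta B(\psi)}=\oint A\,(1+\psi B)^{\beta^2+1}\frac{d\psi}{\psi^{d+1}}.
\end{gather*}
Write $\xi=u+v+v^*$ with $v^*$ small, and put $h=\log(\xi-x)$. Compared with Step 1, the following changes occur.
\begin{itemize}
\item $\Phi$ acquires the factor $\exp(\beta P(\xi)+dV(\xi)+\vartheta V'(\xi))$.
\item $P_F$ changes by $-2\beta h$, and $f_F$ changes by $-2d\cdot h-2\vartheta\partial_\xi h$.
\item Writing both Euler classes in terms of $\xi-x$ costs the sign
\[(-1)^{(r-1)(d+\beta^2)+(c-\beta)\beta}.\]
\item For $\cF$, the first Chern class becomes $c-\beta$, the Euler characteristic increases by $d$, and $N$ increases by $(r-1)d+(c-\beta)\beta$.
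\end{itemize}
Let $\mathsf r=y_w^*/y_w$ at $z=v$. Since $\oint h\,d\log y_F=\log y_F(v)$, the quantities $d$ and $\vartheta$ enter through $(\psi\mathsf r)^d\exp(\vartheta\,\partial_\xi\log(\psi\mathsf r))$. The function $\psi\mathsf r$ is holomorphic near $\psi=0$ and is $O(\lambda^{r-1})$. Summing over $d$ produces the form
\[\frac{(\psi\,\partial_\xi\log\mathsf r)^{\beta^2+1}\,d\psi}{\psi(1-\mathsf r)}.\]
Its only pole inside the contour is at $\xi=x_{r-1}$, where $v^*=z_{r-1}$.

Put $e^{\check U}=e^U\prod_{k\le r-2}(x_k-x)$ and $\check\bP=\bP_F-Kh$. The residue is
\[(\psi\,\partial_\xi\mathsf r)^{\beta^2}=\big((-1)^r(v-v^*)e^{\check U(\xi)}/y_F(v)\big)^{\beta^2}.\]
By \eqref{eq:T} and $\beta^2=\beta K$, the remaining changes give the factor
\[e^{\beta(\check\bP_+(v)-\check\bP_+(v^*))}\Big(\frac{v^*}v\Big)^{c\beta}\Big(\frac{(-1)^{r-1}v\,y_F(v)e^{-\check U(\xi)}}{\lambda(1-v^*/v)}\Big)^{\beta^2}.\]
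The product of the two is
\[e^{\beta(\check\bP_+(v)-\check\bP_+(v^*))}(v^*/v)^{c\beta}(-v/v^*)^{\beta^2}.\]
This is exactly the factor by which $T^w$ changes when $\beta_{r-1}=0$ is replaced by $\beta_{r-1}=\beta$.

\emph{Step 3: the residue.} We have shown that $I_\bv(\Phi)$ equals \eqref{eq:w}. Now $\chi_\bv\ge1$ and $tw=\lambda+uw+w^2$. By Lemma \ref{le:poly}, the coefficient of $dw/w$ is a polynomial in $w$. The integral is its value at $w=0$, where $y_w=y$. This is the stated formula.
\end{proof}

\section{Gluing along the spectral curve}\label{sec:glue}

In this section $\equiv$ denotes equality up to a constant and a linear combination of the $\log q_i$. These may depend on the masses and the cohomology classes, but not on the potentials. They will be recovered from leading terms.

\subsection{One moduli space}
Change variables from $\lambda$ to $q$ in Proposition \ref{pr:rank}, using \eqref{eq:J}. Then $I_\bv(\Phi)$ is the coefficient of $q^{\vd/2}$ in $\sum\SW(\beta)G_\beta$, where
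\[G_\beta=r^2(-\lambda)^{(r-1)(\chi-cK)/2}\,e^{-V_0((r^2+1)\chi+c^2-rcK)/2r}\,\sj^{-2}\,T_\beta\]
is a power series in $q^{1/2}$. For the zero potential, $\sj=rq^{(r-1)/2}$ and $\prod z_k^*=q^{(r-1)/2}$. Thus
\begin{equation}\label{eq:lead}
G_0=r^{2-\chi}\kappa_r^{K^2},\qquad\frac{G_\beta}{G_0}=\prod_{k<l}\Big(\frac{\Theta^\circ_k(z_l^*)}{\Theta^\circ_k(z_l)}\Big)^{\beta_k\beta_l}\prod_k\eps^{kc\beta_k}\Big(-\eps^k\prod_{l\ne k}\Theta^\circ_k(z_l)\Big)^{\beta_k^2},
\end{equation}
where $\Theta^\circ_k(z)=(z-z_k)/(z-z_k^*)$.

We need a more symmetric form of $G_\beta$. Put $\hat A=1+(\chi-K^2/8)[pt]\partial_x^2$. Then $\Phi=\exp\int_X(\hat A\bff)(\cE\otimes K^{-1/2})$, and the $H^4$-component of $\hat A\bff$ is $\tilde f=f-(\chi-K^2/8)V$. Put also
\[\tilde c=c-rK/2,\qquad\bar\beta_k=K/2-\beta_k,\qquad\bQ=\bP-KV/2.\]
Equation \eqref{eq:dilog} and the equations $y(z_k)=y(z_k^*)$ give
\begin{equation}\label{eq:bethe}
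\la V,\bQ-P\ra\equiv r(\bQ-P)_0+K\sE(V)+\tfrac r2K\log\lambda.
\end{equation}
Inserting this and $V_0\equiv r\log\lambda$, we obtain
\begin{multline}\label{eq:sym}
\log G_\beta\equiv\oint\tilde f\,d\log y+\frac\chi2\Big(\oint Vd\log y-\log\lambda J\Big)\\-\frac12\la\bQ,\bQ\ra+K\sE(\bQ)+\tilde c\,\bQ_0-\frac{\tilde c(\tilde c-K)}2\log\lambda.
\end{multline}
Twisting by a rational class $D$ replaces $(P,\tilde f,\tilde c)$ by
\[(P+DV,\ \tilde f-DP-\tfrac12D^2V,\ \tilde c+rD).\]
By \eqref{eq:bethe} this preserves the right side of \eqref{eq:sym} up to $\equiv$. Hence potentials evaluated on $\cE\otimes e^{-c/r}$ are governed by \eqref{eq:sym} with $\tilde c=0$.

\subsection{The sheets of the curve}\label{ss:curve}
The coefficients in Theorem \ref{th:main} are Laurent polynomials in the $m_j^{1/2}$. So we may assume that the $a_j$, $j\in\Z$, are distinct. Fix disjoint discs $D_j$ of equal radius around them, and take the $q_i$ small.

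Near $\zeta_j$ the function $x(\zeta)$ is close to a M\"obius map. It has an inverse $t_j(x)$ on $\mathbb P^1\setminus(D_{j-1}\cup D_j)$ with $t_j(\infty)=\zeta_j$. Between the images of $t_i$ and $t_{i+1}$ lies an annulus which doubly covers $D_i$. Its branch points define $u_i$, $\lambda_i$ and a coordinate $z$. The involution $*$ exchanges $t_i$ and $t_{i+1}$.

Factor $t_j/\zeta_j$ into a function holomorphic outside $D_j$ and one holomorphic outside $D_{j-1}$. Since $t_it_{i+1}$ extends over $D_i$, the factors match. Thus $t_j/\zeta_j=\tilde y_j/\tilde y_{j-1}$, where $\tilde y_j=x-a_j+O(1/x)$ has no zeros outside $D_j$. On the $i$-th annulus we have
\[\tilde y_i=\tilde y_{i-1}\zeta/\zeta_i,\qquad \tilde y_i\tilde y_i^*=q_i\tilde y_{i-1}\tilde y_{i+1}.\]
Therefore $y_i=\tilde y_i^{\,r}$ is the function $y$ of Section \ref{sec:hilb} for the trace $ra_i$, the parameter $q_i$, and
\begin{equation}\label{eq:saddle}
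V_i=r\log(-\tilde y_{i-1}\tilde y_{i+1}).
\end{equation}
Put $\sigma_j=r\log t_j$. Then $\omega=\sigma_i-\sigma_{i+1}$ on the $i$-th annulus. So the roots $z_k,z_k^*$ are the points $p_\nu,p_\nu^*$ for $\nu=(i,k)$. Let $\cZ_i$ be the set of all $2r$ zeros of $1-e^{-\omega}$: the roots and the two branch points.

We also need the following form of the determinant formula of \cite{NP}:
\begin{equation}\label{eq:prod}
\tilde y_{i-1}(x)\prod_{j<i}\Big(1-\frac\zeta{t_j(x)}\Big)\prod_{j\ge i}\Big(1-\frac{t_j(x)}\zeta\Big)=\big(x-x(\zeta)\big)\prod_{j<i}\Big(1-\frac\zeta{\zeta_j}\Big)\prod_{j\ge i}\Big(1-\frac{\zeta_j}\zeta\Big).
\end{equation}
The left side is invariant under every local involution, so it is entire in $x$. It grows linearly and vanishes at $x(\zeta)$. This proves \eqref{eq:prod}.

\subsection{Gaussian integration}
Let $\cF_i=\cE_i\otimes e^{a_i-c_i/r}$, and choose $\mathsf L$ with $\mathsf L''=\log$. By Riemann--Roch, the logarithm of the integrand of \eqref{eq:int} is
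\begin{equation}\label{eq:ext}
-\sum_{j=1}^n\int_X(\hat A\mathsf L)\big(\cF_{j-1}^\vee\otimes\cF_j\otimes e^{\delta_j/r}\big).
\end{equation}
This is bilinear in the K\"unneth components. So inserting the integrand amounts to applying the exponential of a second order differential operator in the potentials, and then setting the potentials equal to zero. Let $\Psi_\beta$ be the result of doing so to $\prod_iG_{(\beta_{i,k})_k}(q_i)$.

The operator has four kinds of terms: $\partial_V\partial_{\tilde f}$, $\partial_P\partial_P$, $\partial_P\partial_{\tilde f}$ and $\partial_{\tilde f}\partial_{\tilde f}$. The first two have the same kernel $-\mathsf L$. The third is linear in the $\delta_j$. We evaluate the result in three stages, order by order in the $q_i$.

First, \eqref{eq:sym} is linear in $\tilde f$. So $\partial_{\tilde f}$ may be replaced by integration against $d\log y_i$.

Second, \eqref{eq:sym} is quadratic in $P$, with variation $\oint\dot P\,d\phi$, where
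\[\phi=\bQ_-+\tfrac12K\log(1-\lambda/z^2).\]
Wick's formula gives a determinant $\Delta^{-b_2(X)/2}$ times the exponential of a critical value. For $\delta=0$ the critical point is
\begin{equation}\label{eq:lin}
P_i=\phi_{i-1}+\phi_{i+1}.
\end{equation}

Third, the remaining derivatives are summed by the Lagrange--Good formula \cite{Good}. In multi-index notation it reads
\[\sum_k\frac1{k!}\,\partial_V^k\big(A(V)^kB(V)\big)\Big|_{V=0}=\frac{B(V)}{\det(1-A'(V))}\Big|_{V=A(V)}.\]
The fixed point equation is \eqref{eq:saddle}. By \eqref{eq:second}, applied to $V/r$, the derivative of $d\log y$ with respect to $\bff^0$ is the form $-\la\,,\ra$ on derivatives. This is also the covariance in the second stage. So the determinant is again $\Delta$.

Put $\rho_i=\oint_i\log y_{i+1}\,d\log y_i$, where $\oint_i$ is taken around $D_i$. Then $\oint_iV_i\,d\log y_i\equiv\rho_{i-1}+\rho_i$, and the $\hat A$-term of \eqref{eq:ext} is $-(\chi-K^2/8)\sum\rho_i$. Altogether,
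\begin{multline}\label{eq:crit}
\log\Psi_\beta\equiv\Omega+\sum_{i=1}^n\Big(-\frac12\la\bQ_i,\bQ_i\ra+K\sE(\bQ_i)-\frac12\oint_iP_i\,d\phi_i+\frac{K^2}8\rho_i\Big)\\-\sum_{j=1}^n\delta_j\oint_j(\phi_j-\phi_{j-1})\,d\log t_j.
\end{multline}
Here $\phi$ solves \eqref{eq:lin}, the last sum is the part of \eqref{eq:ext} linear in $\delta$, and
\[\Omega=-\frac{e(X)}2\log\Delta-\frac\chi2\sum_i\log\lambda_iJ_i+(\text{terms quadratic in the }\delta_j).\]

\emph{The term $\Omega$ is independent of $r$ up to a constant}, when $q_i,m_j,\delta_j$ are fixed. Indeed, $\Delta$ depends only on the $u_i$ and $\lambda_i$, and $J_i$ is $r^2$ times its rank one value. The class $\delta_j$ enters only through $(\delta_j/r)\,d\log y=\delta_j\,d\log\tilde y$. As \eqref{eq:crit} also holds for $r=1$, we can eliminate $\Omega$ by means of \eqref{eq:CO}.

\subsection{Solution of the linear equation}
By linearity, $\phi_i=K\psi_i+\varphi_i$, where $\varphi_i$ is linear in the $\bar\beta_\nu$.

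\paragraph{The field $\varphi$.}
Equation \eqref{eq:lin} gives $\varphi_i+\varphi_i^*=\varphi_{i-1}+\varphi_{i+1}$ up to a constant. So the forms $d(\varphi_j-\varphi_{j-1})$ on the sheets glue to a meromorphic form on $\C^*/q^\Z$. It has residues $\bar\beta_\nu$ at $p_\nu$ and $-\bar\beta_\nu$ at $p_\nu^*$, and no period around $\partial D_j$. Hence on the $j$-th sheet
\begin{equation}\label{eq:varphi}
\varphi_j-\varphi_{j-1}=\sum_\nu\bar\beta_\nu\log\big(\Theta_\nu(\zeta)/\Theta_\nu(\zeta_j)\big).
\end{equation}

\paragraph{The field $\psi$.}
For $j<l$ put $\ell_{jl}=\log(1-e^{\sigma_l-\sigma_j})$. These functions decay geometrically in $l-j$. The sum $A_i=\sum_{j\le i<l}\ell_{jl}$ is holomorphic and bounded outside $D_i$. On the $i$-th annulus write
\[A_i=\ell+\sum_{l\ne i,i+1}b_l+\ell_\circ.\]
Here $\ell=\ell_{i,i+1}$, while $b_l=\ell_{il}$ for $l>i+1$ and $b_l=\ell_{l,i+1}$ for $l<i$. The $b_l$ are holomorphic on the annulus, and the rest $\ell_\circ$ is holomorphic on $D_i$. We have
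\[(A_i-\ell)+(A_i-\ell)^*=A_{i-1}+A_{i+1},\qquad \ell=\sum_{v\in\cZ_i}\log(1-v/z)+U-V_-.\]
It follows that
\[\psi_i=\tfrac12\big(A_i-A_i(\infty)\big)=(\psi_{i-1}+\psi_{i+1}+W)_-+\frac12\sum_{v\in\cZ_i}\log(1-v/z)\]
solves \eqref{eq:lin}. Let $\psi_i^{\rm reg}(v)$ be its value at $v\in\cZ_i$ with the singular term omitted. Then
\begin{equation}\label{eq:reg}
2\psi_i^{\rm reg}(v)=\Big(\log z\partial_z\omega+\sum_lb_l+\ell_\circ\Big)(v)-A_i(\infty).
\end{equation}

\paragraph{Reciprocity.}
Write $\{A,B\}=\oint_iA\,dB$. We will apply the residue theorem to forms built from finitely many sheets. The sum of their integrals around all discs is the integral over a large circle. On the $i$-th annulus, a holomorphic form and its image under $*$ have opposite integrals. So terms that are exchanged by $*$ cancel.

\begin{lemma}\label{le:easy}
Let $s_\nu=z_k-z_k^*$ for $\nu=(i,k)$. Apart from $\Omega$ and the term $K^2\mathfrak B_r$ which involves only $\psi$ and $\rho$, the right side of \eqref{eq:crit} is $\equiv$
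\begin{multline*}
\sum_{\nu<\mu}\bar\beta_\nu\bar\beta_\mu\log C_{\nu\mu}+\sum_\nu\bar\beta_\nu^2\log\frac{\theta(\eps^k)\sqrt{g_0(p_\nu)g_0(p_\nu^*)}}{\theta'(1)\,s_\nu}+\sum_{j,\nu}\delta_j\bar\beta_\nu\log\Theta_\nu(\zeta_j)\\
+\frac12\sum_{j,\,l>j}K(\delta_j-\delta_l)\log\big(1-(\zeta_l/\zeta_j)^r\big).
\end{multline*}
\end{lemma}

\begin{proof}
The coefficient of $K\bar\beta_\nu$ is $\psi_i^{\rm reg}(z_k^*)-\psi_i^{\rm reg}(z_k)$. It vanishes by \eqref{eq:reg}, because $t_i^r=t_{i+1}^r$ at a node and $z\partial_z\omega$ is $*$-invariant.

Put $P_i=\varphi_{i-1}+\varphi_{i+1}$. The $i$-th annulus contributes the following terms quadratic in $\bar\beta$:
\[\sum_{k<l}\bar\beta_k\bar\beta_l\log\frac{\Theta^\circ_k(z_l^*)}{\Theta^\circ_k(z_l)}+\frac12\sum_k\bar\beta_k^2\log\frac{-s_k^2}\lambda+\frac12\sum_k\bar\beta_k\big(P_{i,-}(z_k^*)-P_{i,-}(z_k)\big).\]
Now $P_{i,-}=\varphi_i-\sum\bar\beta_l\log\Theta_l^\circ$, and $\varphi_{i-1}$ takes equal values at $z_k$ and $z_k^*$. So the last sum is computed by \eqref{eq:varphi}. For $\mu\ne\nu$ the functions $\Theta^\circ$ cancel, and $C_{\nu\mu}$ remains. For $\mu=\nu$ we use $d\log\zeta/dz=s/zg_0$. It shows that the ratio of the values of $\Theta_\nu/\Theta^\circ_k$ at $z_k^*$ and $z_k$ is a constant times
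\[\lambda\,\theta(\eps^k)^2g_0(p_\nu)g_0(p_\nu^*)\big/\big(\theta'(1)^2s_\nu^4\big).\]
This gives the first two sums of the lemma.

The third sum follows from \eqref{eq:varphi}, since $\oint_j\log\Theta_\nu\,d\zeta/\zeta$ is constant. For the fourth, apply reciprocity to $\sum_{k\le j<l}\ell_{kl}\,d\sigma_k$. Only $D_j$ contributes, and we get $\oint_j(A_j-A_{j-1})d\sigma_j=0$. So only the constant $A_j(\infty)-A_{j-1}(\infty)$ survives.
\end{proof}

\subsection{The coefficient of $K^2$}
Put $S_r=\sum_{j=1}^n\sum_{l>j}\log(1-(\zeta_l/\zeta_j)^r)$.

\begin{proposition}\label{pr:K2}
We have
\[24(\mathfrak B_r-\mathfrak B_1)\equiv6(rS_r-S_1)+\log\mathcal T+\sum_\nu\log\frac{s_\nu^6\big(g_0(p_\nu)-g_0(p_\nu^*)\big)^6}{g_0(p_\nu)^3g_0(p_\nu^*)^3}.\]
\end{proposition}

\begin{proof}
Sums over $i$ run over $\Z/n$. We write $\sum_{\cZ_i}F$ for the sum of the values of $F$ on $\cZ_i$.

\emph{Step 1: contour integrals.} Put $F=\psi_{i-1}+\psi_{i+1}+W$. The coefficient of $K^2$ in $-\frac12\la\bQ_i,\bQ_i\ra+K\sE(\bQ_i)$ is
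\[\equiv-\frac12\la F,F\ra+\frac12\sum_{\cZ_i}F_++\frac18\sum_{\substack{v,v'\in\cZ_i\\v'\ne v^*}}\log\Big(1-\frac{vv'}\lambda\Big)=\frac12\{F,\psi_i\}+\frac14\sum_{\cZ_i}\psi_i^{\rm reg}.\]
Hence $\mathfrak B_r\equiv\sum_i\big(\frac12\{W,\psi_i\}+\frac14\sum_{\cZ_i}\psi_i^{\rm reg}+\frac18\rho_i\big)$. Since $U_+=\ell_+$ and $dV=2\,d\log y_i-d\omega$, we have
\[2\{W,\psi_i\}=\{\ell,A_i\}-\tfrac12\{A_i,\omega\}+rA_i(\infty).\]
The last term cancels against \eqref{eq:reg}.

If $h$ is holomorphic on $D_i$, the residue theorem on the annulus and $d\ell^*=d\ell+d\omega$ give
\begin{equation}\label{eq:tame}
\{\ell,h\}=-\frac12\sum_{\cZ_i}h+\frac12\{h,\omega\}.
\end{equation}
With $h=\ell_\circ$ this removes $\ell_\circ$. Also $\{\ell,\omega\}=0$. Therefore
\begin{equation}\label{eq:B1}
8\mathfrak B_r\equiv\sum_i\Big(\sum_l\big(2\{\ell,b_l\}-\{b_l,\omega\}+\textstyle\sum_{\cZ_i}b_l\big)+\sum_{\cZ_i}\log z\partial_z\omega+\rho_i\Big).
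\end{equation}

\emph{Step 2: the Steinberg relation.} For $b=b_l$ we have $e^{\ell-b}+e^{b^*-b-\omega}=1$, and the second term is small on the contour. Hence $\{\ell-b,\,b^*-b-\omega\}=0$. Combine this with \eqref{eq:tame} for $h=b+b^*$, using $\{b^*,\omega\}=\{b,\omega\}$. We get
\[2\{\ell,b\}=-\sum_{\cZ_i}b-\{b,b^*\}+2\{b,\omega\}.\]
Next apply reciprocity to three families of forms, with $j<k<l$ or $j<l$ taken modulo simultaneous shifts by $n$:
\[(\ell_{jk}+\ell_{kl})\,d\ell_{jl},\qquad\ell_{jl}\,d\log(y_{j-1}y_l),\qquad\ell_{jl}\,d\sigma_j.\]
In the first and third family, only terms containing both indices $i$ and $i+1$ survive at $D_i$. In the second, use $d\log y_i^*=d\log y_{i-1}+d\sigma_{i+1}$, and note that the large circle contributes $2r\ell_{jl}(\infty)$. With $\cN=\sum_{l>i+1}b_l+\sum_{l<i}b_l^*$, the results are
\begin{gather}
\sum_{i,l}\{\ell,b_l\}=\sum_{i,l}\{b_l,b_l^*\},\label{eq:R1}\\
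\sum_i\big(\{\ell,V_i\}-\{\cN,\sigma_{i+1}\}\big)=2rS_r,\label{eq:R2}\\
\sum_i\{\ell,\sigma_i\}=0.\label{eq:R3}
\end{gather}
By \eqref{eq:R1}, we have $3\sum\{\ell,b_l\}=\sum\big(2\{b_l,\omega\}-\sum_{\cZ_i}b_l\big)$. So \eqref{eq:B1} becomes
\[24\mathfrak B_r\equiv\sum_i\Big(\sum_{\cZ_i}(\cN+3\log z\partial_z\omega)+\{\cN,\sigma_i-\sigma_{i+1}\}+3\rho_i\Big).\]
Eliminate $\{\cN,\sigma_{i+1}\}$ by \eqref{eq:R2}, and apply \eqref{eq:tame} to $h=V_i$. On $\cZ_i$ we have $V_i/2\equiv\log(\zeta^ry_{i-1})$. Also $\rho_{i-1}\equiv\{\log y_{i-1},\sigma_i\}$. The outcome is
\begin{equation}\label{eq:B2}
24\mathfrak B_r\equiv2rS_r+\sum_i\Big(\sum_{\cZ_i}\log\big(\zeta^ry_{i-1}e^{\cN}(z\partial_z\omega)^3\big)+\{\cN+\log y_{i-1},\sigma_i\}\Big).
\end{equation}

\emph{Step 3: elliptic functions.} Put $G=g_0g_1\cdots g_{r-1}$ and
\[\Pi_i(\zeta)=\prod_{j\le i}\big(1-(\zeta/\zeta_j)^r\big)\prod_{j>i}\big(1-(\zeta_j/\zeta)^r\big).\]
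Multiply the identities \eqref{eq:prod} at the points $\eps^k\zeta$, and let $x\to x(\zeta)$. This gives
\[\log(\zeta^ry_{i-1}e^{\cN})\equiv\log\big(G\,\Pi_i/(1-e^{-\omega})\big).\]
By \eqref{eq:R3}, the last terms of \eqref{eq:B2} therefore sum to $r\sum_i\log\Gamma_i$, where $\log\Gamma_i=\oint_i\log(G/\zeta^r)\,d\zeta/\zeta$.

The zeros of $G$ are the points of the sets $\cZ_j$. It has a pole of order $r+1$ at each $\zeta_j$, and simple poles at the other points $\eps^k\zeta_j$. So $G$ is $\Gamma_i\zeta^r$ times a product of linear factors, normalized as $1-\zeta/p$ outside the contour and $1-p/\zeta$ inside it. Multiply the leading Laurent coefficients of this expression at the $r$ points $\eps^{-k}\zeta_i$, and then over $i$. The zeros contribute $\prod_i\prod_{\cZ_i}\Pi_i$, and the poles contribute $e^{-4rS_r}$. Hence
\[\sum_i\Big(r\log\Gamma_i+\sum_{\cZ_i}\log\Pi_i\Big)\equiv4rS_r+\sum_{j=1}^n\sum_{k\ne0}\sum_{k'\ne k}\log g_{k'}(\eps^{-k}\zeta_j),\]
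where $0\le k,k'<r$. Thus
\begin{equation}\label{eq:B3}
24\mathfrak B_r\equiv6rS_r+\sum_i\sum_{\cZ_i}\log\frac{G\,(z\partial_z\omega)^3}{1-e^{-\omega}}+\sum_{j}\sum_{k\ne0}\sum_{k'\ne k}\log g_{k'}(\eps^{-k}\zeta_j).
\end{equation}

Now subtract the case $r=1$. At the branch points, which are the zeros of $g_0$, the product $g_1\cdots g_{r-1}$ remains. By Weil reciprocity for $g_0$ and $g_k$, these terms and the terms with $k'=0$ add up to $\sum_\nu\log g_0(p_\nu)g_0(p_\nu^*)$. At a root $p$ with partner $p^*=\eps^{k'}p$ we have, up to constants,
\[\frac{g_{k'}}{1-e^{-\omega}}=g_0(p^*),\qquad z\partial_z\omega=s\,\frac{g_0(p)-g_0(p^*)}{g_0(p)g_0(p^*)}.\]
So $g_0(p_\nu)g_0(p_\nu^*)$ occurs with total exponent $1+2-6=-3$. The remaining factors form $\mathcal T$.
\end{proof}

\section{Proofs of Theorems \ref{th:main} and \ref{th:S}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:main} (Trace formula)}
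Fix the second Chern classes. Twisting all sheaves by a large multiple of $H$ changes neither \eqref{eq:int} nor $\Psi$. By Theorem \ref{th:moc} and Proposition \ref{pr:rank}, the integral is then the coefficient of $\prod q_i^{\vd(M_i)/2}$ in $\sum\SW(\beta)\Psi_\beta$.

Subtract from \eqref{eq:crit} its rank one case, which is given by \eqref{eq:CO}. Insert Lemma \ref{le:easy} and Proposition \ref{pr:K2}. Since $\bar\beta_\nu^2=K^2/4$, the factors $s_\nu$ and $g_0(p_\nu)g_0(p_\nu^*)$ cancel. Also $\prod_{0<k<r}\theta(\eps^k)/\theta'(1)$ is a constant times $\eta(r\tau)^2/\eta(\tau)^{2r}$. We obtain
\begin{gather}
[\Psi_0]=\mathcal U\,\big[\eta(\tau)^{-e(X)}\mathcal A\,\mathcal B^{K^2/24}\big],\notag\\
\Big[\frac{\Psi_\beta}{\Psi_0}\Big]=\Big[\prod_{\nu<\mu}C_{\nu\mu}^{\beta_\nu\beta_\mu}\prod_\nu\Big(\frac{\prod_j\Theta_\nu(\zeta_j)^r}{\prod_{\mu\ne\nu}C_{\nu\mu}}\Big)^{\beta_\nu^2/2}\prod_{\nu,j}\Theta_\nu(\zeta_j)^{-\gamma_j\beta_\nu}\Big].\label{eq:ratio}
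\end{gather}

As the $q_i$ tend to zero, $\Theta_\nu$ tends to $\Theta_k^\circ$ on its own annulus. It tends to $1$ at the $\zeta_j$ with $j\le i$ and on earlier annuli. It tends to $\eps^k$ at the $\zeta_j$ with $j>i$ and on later annuli. We claim that
\begin{equation}\label{eq:Bsq}
B_\nu^2=\prod_j\Theta_\nu(\zeta_j)^r\prod_{\mu\ne\nu}C_{\nu\mu}^{-1}.
\end{equation}
Apply Weil reciprocity to $\Theta_\nu^r$ and $g_1\cdots g_{r-1}$. The derivatives of the latter with respect to $\log\zeta$ at $p_\nu$ and $p_\nu^*$ are opposite, and $\prod_l\Theta_\nu(\eps^l\zeta)=1$. So $\prod_{\mu\ne\nu}\Theta_\nu(p_\mu)\Theta_\nu(p_\mu^*)$ is a constant times $\prod_j\Theta_\nu(\zeta_j)^{r-2}$. This is \eqref{eq:Bsq} up to a constant. The constant is $1$ because $\Theta^\circ_k(z_l)\Theta^\circ_k(z_l^*)=\eps^k$. Thus \eqref{eq:ratio} equals $[R_\beta]$.

It remains to compare leading terms. The $j$-th complex in \eqref{eq:int} has rank
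\[\tfrac12\big(\vd(M_{j-1})+\vd(M_j)\big)-\chi+\tfrac12\gamma_j(rK-\gamma_j).\]
So the constant term of $\Psi_\beta$ is $\prod m_j^{-\chi+\gamma_j(rK-\gamma_j)/2}$ times the product over $i$ of the numbers $G_\beta$ in \eqref{eq:lead}. We have $c_n-\sum_{i<j\le n}\gamma_j\equiv c_i$ modulo $r$. The limits above then show that the constant term of $R_\beta$ is the product of the ratios in \eqref{eq:lead}. Hence $\sum\SW(\beta)\Psi_\beta=\Psi$.\qed

\subsection{Proof of Theorem \ref{th:S} (S-duality)}
The leading term of $\mathcal A$ is a root of unity. That of $\mathcal B$ is a constant times $q^{r^2-1}\prod m_j^{3r(r-1)}$. Therefore
\begin{equation}\label{eq:hat}
\widehat\Psi=\text{const}\cdot\prod_jm_j^{e_j}\cdot\eta(\tau)^{-e(X)}\mathcal A\,\mathcal B^{K^2/24}\sum_\beta\SW(\beta)R_\beta,
\end{equation}
where the rational number $e_j$ depends only on $X$, $r$ and $\gamma_j$.

Put $\vartheta(\alpha;\tau)=\theta_1(\alpha;\tau)/\eta(\tau)$. Up to a root of unity, the first product in $\mathcal A$ is
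\begin{equation}\label{eq:ab}
\prod_{1\le j<l\le n}\Big(\frac{\vartheta(r\alpha_j-r\alpha_l;r\tau)^{1/r}}{\vartheta(\alpha_j-\alpha_l;\tau)}\Big)^{\delta_j\delta_l}\prod_{j=1}^n\Big(\frac{\eta(r\tau)^{1/r}}{\eta(\tau)}\Big)^{\delta_j^2}.
\end{equation}
So a power of \eqref{eq:hat} makes sense for generic $(\tau,\alpha,m)$, once we choose a \emph{labelling}. This consists of an order of the nodes, one of the two points of each node, and a lift $p_\nu\in\C^*$ of that point.

Call a labelling \emph{admissible} if
\[\prod_\nu p_\nu^{2r}\in\Big(q\prod_j\zeta_j^2\Big)^{r(r-1)}q^{2r^2\Z}.\]
By Abel's theorem for $g_1\cdots g_{r-1}$, the quotient $\prod p_\nu^{2r}/\prod\zeta_j^{2r(r-1)}$ is always an integral power of $q$. The leading terms show that our initial labelling is admissible. Admissibility is therefore preserved by analytic continuation.

We show that \eqref{eq:hat} is independent of the admissible labelling, up to roots of unity of bounded order. The order of the nodes plays no role, so there are two moves to consider.

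First, replace each $p_\nu$ by $q^{l_\nu}p_\nu$, where $\sum l_\nu\equiv0$ modulo $r$. Then $\Theta_\nu$ is multiplied by $\eps^{-kl_\nu}$, and $B_\nu$ by $\eps^{k\sum l_\mu}=1$. Since $\sum\gamma_j$ is divisible by $r$, each $R_\beta$ is unchanged. So is $\mathcal B$, while $\mathcal A$ changes by a root of unity.

Second, exchange $p_\nu$ and $p_\nu^*$. This inverts $\eps^k$, $\Theta_\nu$, $B_\nu$ and each $C_{\nu\mu}$, and it multiplies $B_\mu$ by $C_{\nu\mu}$. Substitute $K-\beta_\nu$ for $\beta_\nu$. The sum over $\beta$ is then multiplied by $(-1)^\chi/R'$, where $R'$ is the value of $R_\beta$ with $\beta_\nu=K$ and all other entries zero. By \eqref{eq:Bsq}, the factor $\mathcal A\,\mathcal B^{K^2/24}$ is multiplied by $R'$ times a root of unity.

Hence a power $\widehat\Psi^N$ is a symmetric meromorphic function of the zeros of the $g_k$. It is therefore single-valued and meromorphic.

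The $g_k$ are symmetric in the pairs $(\alpha_j,m_j)$ and elliptic in each $\alpha_j$. A power of \eqref{eq:ab} is elliptic, and is symmetric in the pairs $(\alpha_j,\gamma_j)$. The shift $\alpha_j\mapsto\alpha_j+r\tau$ preserves admissibility and each $\Theta_\nu(\zeta_j)$. This proves (1) and (3).

For (2), write $\zeta/p_\nu=e^{2\pi\mathrm i\alpha}$, so that $\Theta_\nu=e^{\pi\mathrm ik/r}\theta_1(\alpha)/\theta_1(\alpha+k/r)$. By the transformation law of theta functions with characteristics, these quotients are invariant under a principal congruence subgroup. We take its level to be a multiple of $2r^2$, so that it preserves admissibility.

The $g_k$ with $k\ne0$ are linear combinations of logarithmic derivatives of these quotients, so they have weight one. Hence nodes go to nodes, each $R_\beta$ is invariant, and $g_0(p_\nu)-g_0(p_\nu^*)$ has weight two. The weight of $\mathcal B$ is
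\[6n(1-r)+3n(r-1)(r-2)+12n(r-1)=3nr(r-1).\]
The expression \eqref{eq:ab} has index zero and weight $-\frac{r-1}{2r}\sum\delta_j^2$. The total weight of \eqref{eq:hat} is therefore
\[-\frac{e(X)}2+\frac{r-1}{2r}\sum_{j=1}^n\Big(\frac{r^2K^2}4-\delta_j^2\Big)=\mathsf w.\]
This completes the proof.\qed

\end{document}
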